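\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathrm{R}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Zer}{Zer}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ini}{in}

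\title{A real B\'ezout inequality for all Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\R$ be a real closed field and let
$\R^k=V_0\supset V_1\supset\dots\supset V_\ell$, where $V_r$ is cut out of
$V_{r-1}$ by polynomials of degree at most $d_r$ and has real dimension at
most $k_r$. Assuming only that $d_1\le\dots\le d_\ell$, we prove that the sum
of the Betti numbers of $V_\ell$ is at most
\[
(2d_1-1)^{k-k_1}(2d_2-1)^{k_1-k_2}\cdots(2d_\ell-1)^{k_{\ell-1}}.
\]
We also prove the corresponding bound for each Betti number of the
realizations of sign conditions on $V_\ell$, which is tight up to a factor
$O(1)^k$. Barone and Basu proved bounds of this shape for the number of
connected components, with a factor $O(k)^{2k}$ and under growth conditions on
the degrees, and conjectured that they hold for all Betti numbers. As
applications of the method, we bound the Betti numbers of a real variety by
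its Hilbert function, and by its degree and dimension alone.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\R$ is a real closed field with algebraic closure $\C$, and
$\Zer(\cQ,\R^k)$ is the set of common zeros in $\R^k$ of a family of
polynomials $\cQ$. If $\cP\subset\R[X_1,\dots,X_k]$ is finite, the elements
$\sigma\in\{0,1,-1\}^{\cP}$ are called \emph{sign conditions}, and the
\emph{realization} of $\sigma$ on $V\subset\R^k$ is
\[
\RR(\sigma,V)=\{x\in V\mid \sign P(x)=\sigma(P)\text{ for all }P\in\cP\}.
\]
We fix an arbitrary field of coefficients for homology. For a semi-algebraic
set $S$, or a pair of such sets, $b_i(S)$ is the $i$-th Betti number and
$b(S)=\sum_i b_i(S)$. All constants implied by $O(\cdot)$ are absolute, unless
indicated by a subscript.

We are concerned with bounds on $\sum_\sigma b_i(\RR(\sigma,V))$, for a real
variety $V$, that keep apart the degrees of the different polynomials involved.
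Suppose that $V$ has real dimension $k'$ and is defined in degree at most $d_0$.
Write $d_P=\deg P$ and $d_\cI=\prod_{P\in\cI}d_P$. The main theorem of
\cite[Chapter 3]{Bar}, due to Barone and Basu \cite{BB12}, bounds
$\sum_\sigma b_0(\RR(\sigma,V))$ by
\begin{equation}\label{eq:old}
\sum_{\substack{\cI\subset\cP\\ j=\#\cI\le k'}}4^{j}
\Bigl(\tbinom{k+1}{k'-j}(2d_0)^{k-k'}d_\cI
\max_{P\in\cI}\{2d_0,d_P\}^{k'-j}+2(k-j+1)\Bigr).
\end{equation}

In \cite{BB16} the same authors allowed $V$ to be cut out in $\ell\le k$ steps,
with degrees $d_1,\dots,d_\ell$ and intermediate real dimensions at most
$k_1,\dots,k_\ell$. For $s$ polynomials of degree at most $d$ they obtained
\begin{equation}\label{eq:old2}
\sum_\sigma b_0(\RR(\sigma,V))\le
O(k)^{2k}(sd)^{k_\ell}\prod_{r=1}^{\ell}d_r^{k_{r-1}-k_r}
\qquad(k_0=k),
\end{equation}
provided that $2\le d_1\le d_2$ and that each later term of
$d_1,\dots,d_\ell,d$ is at least $k+1$ times the preceding one. They
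conjectured that their bounds extend to the sum of all Betti numbers. Basu and
Rizzie \cite{BR} made progress on this for degree sequences of length two, and
left the general case open.

\subsection{Main results}

We prove the conjecture. At the same time we remove the growth conditions and
replace $O(k)^{2k}$ by $O(1)^k$.

\begin{theorem}\label{thm:main}
Let $\cQ_1,\dots,\cQ_\ell,\cP\subset\R[X_1,\dots,X_k]$ be finite. Let
$1\le d_1\le\dots\le d_\ell$ and $k=k_0\ge k_1\ge\dots\ge k_\ell=k'\ge0$ be
integers. Suppose that the polynomials in $\cQ_r$ have degree at most $d_r$,
that $V_r=\Zer(\cQ_1\cup\dots\cup\cQ_r,\R^k)$ has real dimension at most $k_r$,
and that $\deg P\le d_P$ for $P\in\cP$, where $d_P\ge1$. For $\cI\subset\cP$ put
\[
d_\cI=\prod_{P\in\cI}d_P,\qquad
m_\cI=\max\bigl(\{2d_\ell-1\}\cup\{d_P-1\mid P\in\cI\}\bigr).
\]
Then for every $i\ge0$,
\[
\sum_{\sigma}b_i(\RR(\sigma,V_\ell))\le
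\prod_{r=1}^{\ell}(2d_r-1)^{k_{r-1}-k_r}
\sum_{\substack{\cI\subset\cP\\ j=\#\cI\le k'-i}}
4^j\binom{k'}{j}d_\cI\,m_\cI^{k'-j}.
\]
The right-hand side for $i=0$ also bounds $\sum_\sigma b(\RR(\sigma,V_\ell))$.
In particular,
\begin{equation}\label{eq:bezout}
b(V_\ell)\le(2d_\ell-1)^{k'}\prod_{r=1}^{\ell}(2d_r-1)^{k_{r-1}-k_r},
\end{equation}
and if $\#\cP=s$ and $d_\ell$ and all the $d_P$ are at most $d$, then
\begin{equation}\label{eq:simple}
\sum_{\sigma}b_i(\RR(\sigma,V_\ell))\le
O(1)^k\,d^{k'}\prod_{r=1}^{\ell}d_r^{k_{r-1}-k_r}
\sum_{j=0}^{k'-i}\binom sj .
\end{equation}
\end{theorem}

The method also gives bounds in terms of invariants of the variety itself. Let
$H_V(d)$ be the dimension of the space of functions on $V$ given by polynomials
of degree at most $d$.

\begin{theorem}\label{thm:hilbert}
Let $V\subset\R^k$ be defined by polynomials of degree at most $d$, where
$d\ge1$. Then
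\[
b(V)\le 2^{k+1}(k+1)!\,H_V(d).
\]
If $\dim V\le k'$ and $\cP$ consists of $s$ polynomials of degree at most $d$,
then $\sum_\sigma b(\RR(\sigma,V))$ is at most this bound multiplied by
$\sum_{j=0}^{k'}4^j\binom{k'}j\binom sj$.
\end{theorem}

The degree of an algebraic subset of $\C^k$ is the sum of the degrees of its
irreducible components. The next bound does not depend on $k$.

\begin{theorem}\label{thm:degree}
Let $p,D,d\ge1$. Let $X\subset\C^k$ be an algebraic set defined over $\R$, of
dimension at most $p$ and degree at most $D$, and let $\cP$ consist of $s$
polynomials of degree at most $d$. Then
\[
\sum_\sigma b(\RR(\sigma,X\cap\R^k))\le
O(1)^p\,D\,\bigl((s+p)d+pD\bigr)^p .
\]
\end{theorem}

\subsection{A few remarks}

\begin{remark}
For $\ell=1$ and $d_1=d_0$, the bound of Theorem \ref{thm:main} on the sum of
\emph{all} Betti numbers is smaller, term by term, than the bound
\eqref{eq:old} on $b_0$. Indeed $\binom{k'}{j}\le\binom{k+1}{k'-j}$.
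\end{remark}

The following variant of the examples in \cite{BB12,BB16} shows that
\eqref{eq:simple} is tight up to a factor $O(1)^k$ whenever $0\le i<k'$,
$s\ge k'-i$ and $d\ge2$.

\begin{example}
Let $\cQ_r$ consist of the polynomials $\prod_{a=1}^{d_r}(X_u-a)$ with
$k_r<u\le k_{r-1}$. Then $V_\ell$ is a union of $\prod_r d_r^{k_{r-1}-k_r}$
parallel copies of $\R^{k'}$. Put $j=k'-i$, and let $\cP$ consist of $j$ groups
of $\lfloor s/j\rfloor$ polynomials. For $u<j$, the polynomials of group $u$
depend only on $X_u$ and have $d$ real roots each, all these roots being
distinct. The last group consists of widely separated translates of
\[
\sum_{u=j}^{k'}\prod_{a=1}^{\lfloor d/2\rfloor}(X_u-a)^2-\eps ,
\]
which for small $\eps>0$ defines $\lfloor d/2\rfloor^{i+1}$ spheres of dimension
$i$ in $\R^{i+1}$. The sign conditions with one zero in each group contribute
at least
\[
\lfloor s/j\rfloor^{j}\,d^{j-1}\lfloor d/2\rfloor^{i+1}
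\prod_r d_r^{k_{r-1}-k_r}
\]
to $\sum_\sigma b_i$, while $\sum_{a\le j}\binom sa\le(3s/j)^j$.
\end{example}

\begin{remark}
The factor $2^k$ implicit in \eqref{eq:bezout} cannot be replaced by $c^k$ with
$c<2$. A non-singular complete intersection of $m$ hypersurfaces of degree $d$
in $\PP^k_\co$ has total Betti number $\binom{k-1}{m-1}d^k+O_k(d^{k-1})$. By a
construction of Itenberg and Viro (see \cite{Ber}), the total Betti number
modulo $2$ of the real part can have the same leading term. Removing the
hyperplane at infinity does not affect this term, and
$\binom{k-1}{m-1}\ge2^{k-1}/k$ for $m=\lceil k/2\rceil$.

The constant in Theorem \ref{thm:hilbert} is optimal up to $O(1)^k$. For
$V=\{1,\dots,d\}^k$ we have $b(V)=d^k$, while
$H_V(d)\le\binom{d+k}{k}\sim d^k/k!$ as $d\to\infty$.
\end{remark}

\begin{remark}
In the setting of Theorem \ref{thm:degree}, Basu and Parida \cite{BP} bound
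$\sum_\sigma b_0$ by $O(1)^pD^p((sd)^p+D)$, assuming that every component of $X$
has full real dimension at each of its real points. Their examples have order
$D(sd)^p+D^{p+1}$, and they ask how to close the gap. For each fixed $p$,
Theorem \ref{thm:degree} shows that the examples give the true order, for all
Betti numbers and without that assumption. However, our constant in front of
$D^{p+1}$ is $O(p)^p$, and we do not know whether it can be lowered to $O(1)^p$.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

We attach to a real variety $V$ a polynomial $M_V(u)$ with non-negative
coefficients, of degree at most the real dimension of $V$. The value $M_V(e-1)$
counts the complex critical points of a generic polynomial of degree $e$ on the
Zariski closures of the strata of $V$. The count uses weights taken from real
stratified Morse theory, so that $M_V$ controls the Betti numbers of sign
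conditions on $V$ (Proposition \ref{prop:signs}).

The central step (Proposition \ref{prop:key}) is the inequality
\[
M_{V\cap\Zer(Q,\re^k)}(e-1)\le M_V(e-1)
\]
for a non-negative polynomial $Q$ of degree at most $e$. As $t\to\infty$, the
sublevel sets of $f+tQ$ on $V$ shrink to those of $f$ on $V\cap\Zer(Q,\re^k)$.
Each real critical value of $f$ on the smaller set must therefore attract
enough critical values of $f+tQ$. Critical values are the roots of irreducible
discriminants, and irreducibility turns this statement about one real root into
a divisibility, which accounts for the complex roots as well.

No constant is lost in this step, so it can be repeated. Between two steps we
raise $e$, and the cost of doing so is governed by the degree of $M_V$.

\subsection{Connection to prior work}

The proofs in \cite{Bar,BB12,BB16} approximate $V$ by complete intersections,
which we do not do. Stratified Morse theory \cite{GM} was applied to the
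conjecture in \cite{BR}. Our weights are an unsigned variant of the
multiplicities in Kashiwara's characteristic cycle \cite{KS}. Characteristic
cycles are used to bound $\ell$-adic Betti numbers in \cite{SFFK}. Counting
critical points by polar degrees is classical (see \cite{SS,MRWW}), as is the
projective duality behind Lemma \ref{lem:disc} (see \cite{GKZ}). We include
proofs of the forms that we need. The reduction from sign conditions to
algebraic sets is adapted from \cite{BPR05}.

Theorem \ref{thm:hilbert} is modelled on Lech's inequality between multiplicity
and colength \cite{Lech}. It implies a conjecture of Basu and Sombra \cite{BS}
for all Betti numbers (Corollary \ref{cor:BS}). Walsh
\cite[Theorems 1.4 and 1.5]{Wal} proved variants of that conjecture for $b_0$,
with unspecified constants, and expected his methods to give the conjecture
itself. Generic projections are also the route to independence of $k$ in
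\cite{BP}.

Section \ref{sec:prelim} collects the facts we need about Morse theory, polar
degrees and discriminants. Theorem \ref{thm:main} is proved in Section
\ref{sec:main}, and Theorems \ref{thm:hilbert} and \ref{thm:degree} in Section
\ref{sec:app}.

\section{Certain preliminaries}\label{sec:prelim}

\subsection{Conventions}

Fix the numbers of variables and of polynomials, and their degrees. By Hardt
triviality and quantifier elimination, the space of coefficients splits into
finitely many semi-algebraic sets, defined over the real algebraic numbers, on
each of which all the invariants in our theorems are constant over every real
closed field (see \cite[Chapters 5 and 6]{BPRbook}). By the Tarski--Seidenberg
principle we may therefore assume that $\R=\re$.

Let $E_e$ be the space of real polynomials of degree at most $e$ in $k\ge1$
variables, and $E_e^\co$ its complexification. For even $e\ge2$, let
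$E_e^+\subset E_e$ be the open set of polynomials whose part of degree $e$ is
positive definite. Such polynomials have compact sublevel sets. The word
\emph{generic} means outside a proper algebraic subset.

\begin{lemma}\label{lem:shrink}
Let $(K_t)_{t>0}$ be a semi-algebraic family of compact sets that decreases as
$t$ grows, and let $K=\bigcap_tK_t$. For all large $t$, the inclusion
$K\subset K_t$ induces an isomorphism in homology.
\end{lemma}

\begin{proof}
By Hardt triviality, the inclusions $K_{t'}\subset K_t$ are homotopy
equivalences for all large $t<t'$ (see \cite[Chapter 4]{Bar}). Now use the
continuity of \v Cech cohomology, which agrees with singular cohomology on
compact semi-algebraic sets.
\end{proof}

\subsection{Stratified Morse theory}

For each real algebraic set $V\subset\re^k$ we fix a finite Whitney
stratification by connected semi-algebraic analytic submanifolds
\cite[Section 9.7]{BCR}. For $\re^k$ itself we take a single stratum. The Zariski
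closure $Z_A\subset\co^k$ of a stratum $A$ is irreducible, because $A$ is
connected and analytic, and $\dim_\co Z_A=\dim A$. We write $\mathcal Z(V)$ for
the set of these closures, and $\reg Z$ for the non-singular locus of $Z$.

A pair $(x,\xi)$ is \emph{conormal} to $A$ if $x\in A$ and $\xi$ is a linear
form vanishing on $T_xA$. These pairs form a semi-algebraic manifold of dimension
$k$. A conormal pair is \emph{degenerate} if $\xi$ vanishes on some limit at $x$
of tangent spaces to another stratum $A'$. It then lies in the frontier of the
set of pairs conormal to $A'$. Hence the degenerate pairs form a closed
semi-algebraic subset of dimension less than $k$.

Let $(x,\xi)$ be non-degenerate. Take a smooth function $g$ with $g(x)=0$ and
$dg_x=\xi$. Let $N$ be a \emph{normal slice}, that is, the intersection of $V$
with a small closed ball around $x$ in a submanifold of dimension $k-\dim A$
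transverse to $A$. The \emph{weight} of $(x,\xi)$ is the total Betti number of
the normal Morse data,
\[
\nu(x,\xi)=b\bigl(N\cap\{|g|\le\eta\},\,N\cap\{g=-\eta\}\bigr),
\qquad 0<\eta\ll1 .
\]
A point $x\in A$ is a \emph{critical point} of a polynomial $f$ on $V$ if
$(x,df_x)$ is conormal to $A$. It is \emph{Morse} if this pair and the Hessian of
$f|_A$ at $x$ are both non-degenerate, and its weight is then $\nu(x,df_x)$.

We use the following standard facts; see \cite[Part I, Chapters 3 and 7]{GM} and
\cite[Chapter 5]{Sch}. The last two come from the theorem that local Morse data
are the product of tangential and normal Morse data.

\begin{enumerate}
\item[(M1)] The weight $\nu(x,\xi)$ does not depend on $N$ or $g$. It is locally
constant on the set of non-degenerate pairs conormal to $A$.
\item[(M2)] Suppose that $f$ has compact sublevel sets, that all its critical
points on $V$ are Morse, and that $c_1<c_2$ are not critical values. Then
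$b(V\cap\{f\le c_2\},V\cap\{f\le c_1\})$ is at most the sum of the weights of the
critical points with values in $[c_1,c_2]$. Equality holds if there is only one
such point.
\item[(M3)] The space $\varinjlim_U H^*(U,U\cap\{f<f(x)\})$, where $U$ runs over
the neighbourhoods of $x$ in $V$, is zero if $x$ is not critical. It has
dimension $\nu(x,df_x)$ if $x$ is a Morse critical point.
\end{enumerate}

By (M1) and semi-algebraicity, $\nu$ takes finitely many values.

\begin{definition}
For $Z\in\mathcal Z(V)$, let $\mu_Z(V)$ be the largest weight of a
non-degenerate pair conormal to a stratum $A$ with $Z_A=Z$.
\end{definition}

\begin{lemma}\label{lem:generic}
Let $e\ge2$, $j\ge0$ and $e_1,\dots,e_j\ge1$. Let
$(f,F_1,\dots,F_j)\in E_e\times E_{e_1}\times\dots\times E_{e_j}$ be generic, and
put $Y=\Zer(\{F_1,\dots,F_j\},\re^k)$. Then for each stratum $A$ of $V$ the
functions $F_a|_A$ have independent differentials along $A\cap Y$, so that the
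sets $A\cap Y$ form a Whitney stratification of $V\cap Y$. Every critical point
$x\in A\cap Y$ of $f$ on $V\cap Y$ is Morse, lies in $\reg Z_A$, and has weight
at most $\mu_{Z_A}(V)$.
\end{lemma}

\begin{proof}
Independence of the differentials and non-degeneracy of the Hessians follow from
the semi-algebraic Sard theorem, by varying the constant terms of the $F_a$ and
the linear part of $f$.

At a critical point $x\in A\cap Y$ there is $\lambda\in\re^j$ such that
$\xi=df_x-\sum_a\lambda_a(dF_a)_x$ vanishes on $T_xA$. Let $\Sigma$ be the set of
pairs conormal to $A$ that are degenerate or lie over a singular point of $Z_A$.
Then $\dim\Sigma<k$. For fixed $(x,\xi,\lambda)\in\Sigma\times\re^j$, the
equations $F_a(x)=0$ and $df_x-\sum_a\lambda_a(dF_a)_x=\xi$ impose $j+k$
independent affine conditions on $(f,F_1,\dots,F_j)$. Hence
$(x,\xi)\notin\Sigma$ for a generic tuple.

Let $\tau$ be a limit at $x$ of tangent spaces to another stratum $A'$. By
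Whitney's condition (a), $\tau\supset T_xA$. So $\tau$ is transverse to $T_xY$,
and $\tau=T_xA+(\tau\cap T_xY)$. Since $\xi$ does not vanish on $\tau$, the form
$df_x$ does not vanish on $\tau\cap T_xY$. Every limit at $x$ of tangent spaces
to $A'\cap Y$ has this form, so $x$ is Morse.

Finally, a normal slice to $A\cap Y$ taken inside $Y$ is a normal slice to $A$ in
$V$, and on it $f=f-\sum_a\lambda_aF_a$. By (M1) the weight of $x$ is
$\nu(x,\xi)\le\mu_{Z_A}(V)$.
\end{proof}

\subsection{Polar degrees}\label{sec:polar}

Let $Z\subset\co^k$ be irreducible of dimension $p$. Let $\widetilde Z$ be the
closure of $\{(x,T_xZ)\mid x\in\reg Z\}$ in the product of $\PP^k_\co$ with the
Grassmannian of $p$-dimensional subspaces of $\co^k$. Let $\cT$ be the
tautological bundle of rank $p$ on $\widetilde Z$, and let $h=c_1(\cO(1))$ be the
hyperplane class of $\PP^k_\co$. Put
\[
\delta_q(Z)=\int_{\widetilde Z}h^q\,c_{p-q}(\cT^*),\qquad
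M_Z(u)=\sum_{q=0}^p\delta_q(Z)u^q .
\]
The integers $\delta_q(Z)$ are non-negative, since $\cO(1)$ and $\cT^*$ are
globally generated. Also $\delta_p(Z)=\deg Z$, and $M_{\co^k}(u)=u^k$.

Recall the following consequence of Bertini's theorem (see
\cite[Chapters 12 and 14]{Ful}). Suppose that a bundle of rank $n$ on an
irreducible complex projective variety of dimension $n$ is generated by a space
of sections. Then a generic section in this space has only simple zeros, they
lie in any prescribed dense Zariski open set, and their number is the top Chern
number of the bundle.

\begin{lemma}\label{lem:count}
\begin{enumerate}
\item[(a)] For $e\ge2$, a generic $f\in E_e^\co$ has exactly $M_Z(e-1)$ critical
points on $\reg Z$, all non-degenerate.
\item[(b)] Let $f\in E_2^\co$ and $F_a\in E_{e_a}^\co$ for $1\le a\le j$, where
$e_a\ge1$, and let $m\ge\max\{1,e_1-1,\dots,e_j-1\}$. Consider the points of
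$\reg Z$ at which the $F_a|_Z$ vanish with independent differentials, and at
which $f$ has a non-degenerate critical point on $Z\cap\{F_1=\dots=F_j=0\}$. Their
number is at most
\[
e_1\cdots e_j\sum_{q\ge j}\binom qj\delta_q(Z)\,m^{q-j}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After homogenizing the partial derivatives, $df$ is a section of
$\cT^*\otimes\cO(e-1)$ on $\widetilde Z$. These sections generate the bundle, also
at infinity, as one sees from $f=\lambda^e$ with $\lambda$ affine. The top Chern
class of the bundle is $\sum_q(e-1)^qh^qc_{p-q}(\cT^*)$.

(b) Let $\mathcal E=\cO(-1)\oplus\bigoplus_a\cO(1-e_a)$. The differentials
$df,dF_1,\dots,dF_j$ define a map $\mathcal E\to\cT^*$. Let $\PP(\mathcal E)$ be
the bundle of lines in $\mathcal E$, which has dimension $p+j$, and let
$\mathcal L\subset\mathcal E$ be its tautological line bundle. The restriction of
the map to $\mathcal L$, together with $F_1,\dots,F_j$, is a section of the
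globally generated bundle
\[
(\mathcal L^*\otimes\cT^*)\oplus\bigoplus_a\cO(e_a)
\]
of rank $p+j$. By Lagrange multipliers, each point under consideration gives a
simple zero of this section at a non-singular point. Simple zeros persist under
small perturbations, so their number is at most the top Chern number
\[
e_1\cdots e_j\int_{\PP(\mathcal E)}h^j\sum_q
c_1(\mathcal L^*)^q\,c_{p-q}(\cT^*).
\]
The push-forward of $c_1(\mathcal L^*)^q$ to $\widetilde Z$ is the part of degree
$q-j$ of
\[
c(\mathcal E)^{-1}=(1-h)^{-1}\prod_a\bigl(1-(e_a-1)h\bigr)^{-1}.
\]
This is zero for $q<j$. For $q\ge j$ it is $h^{q-j}$ times a sum of $\binom qj$
numbers, each between $0$ and $m^{q-j}$.
\end{proof}

\subsection{Discriminants}

Fix $e\ge2$. For a polynomial function $\Lambda$ on $E_e^\co$, let
$\deg_0\Lambda$ be its degree in the constant coefficient. Equivalently, it is
the degree of $T\mapsto\Lambda(f-T)$ for generic $f$. Projection along the
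constants shows that
\begin{equation}\label{eq:line}
\begin{gathered}
\text{for generic $f$, the line $\{f-T\mid T\in\co\}$ misses}\\
\text{any given algebraic subset of $E_e^\co$ of codimension at least two.}
\end{gathered}
\end{equation}

For irreducible $Z\subset\co^k$, let $Z^\vee\subset E_e^\co$ be the closure of the
set of polynomials that have a critical point on $\reg Z$ with critical value $0$.

\begin{lemma}\label{lem:disc}
The set $Z^\vee$ is the zero set of an irreducible homogeneous polynomial
$\Delta_Z$, and it determines $Z$. For generic $f$, the roots of $\Delta_Z(f-T)$
are simple, and $x\mapsto f(x)$ is a bijection from the critical points of $f$ on
$\reg Z$ to these roots. In particular, $\deg_0\Delta_Z=M_Z(e-1)$.
\end{lemma}

\begin{proof}
The pairs $(x,g)$ with $x\in\reg Z$, $g(x)=0$ and $dg|_{T_xZ}=0$ form a vector
bundle $W$ over $\reg Z$. It is irreducible of dimension $\dim E_e^\co-1$, and its
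image is dense in the cone $Z^\vee$. The pairs for which the critical point is
non-degenerate form a Zariski open subset of $W$, which is non-empty by Lemma
\ref{lem:count}(a).

Near such a pair $(x,g)$, the critical point is an analytic function $x(g')$ of
the polynomial $g'$. The differential of $g'\mapsto g'(x(g'))$ at $g$ is evaluation
at $x$. Hence $W$ projects locally onto a smooth hypersurface with tangent
hyperplane $\{v\mid v(x)=0\}$. So $Z^\vee$ is an irreducible hypersurface. Moreover,
a generic $g\in Z^\vee$ comes from a unique $x$, which can be read off from the
tangent hyperplane at $g$. Thus $Z^\vee$ determines $Z$.

By \eqref{eq:line}, for generic $f$ the line $\{f-T\}$ meets $Z^\vee$ only at such
generic points. It does so transversally, because the constant $1$ does not vanish
at $x$.
\end{proof}

By \eqref{eq:line} again, if $Z\ne Z'$ and $f$ is generic, then $\Delta_Z(f-T)$ and
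$\Delta_{Z'}(f-T)$ have no common root.

\section{Proof of the main theorem}\label{sec:main}

\begin{notation}
For a real algebraic set $V\subset\re^k$, put
\[
M_V(u)=\sum_{Z\in\mathcal Z(V)}\mu_Z(V)M_Z(u)=\sum_q\delta_q(V)u^q,
\qquad
\Delta_V=\prod_{Z\in\mathcal Z(V)}\Delta_Z^{\mu_Z(V)} .
\]
For a non-zero polynomial $\Delta$ on $E_e^\co$ and $Q\in E_e^\co$, let
$\ini_Q\Delta$ be the non-zero polynomial on $E_e^\co$ defined by
\[
\Delta(f+tQ)=t^{\omega}\,(\ini_Q\Delta)(f)+\text{terms of lower degree in }t .
\]
\end{notation}

The polynomial $M_V$ does not depend on $e$. It has non-negative coefficients and
degree at most $\dim V$, and $M_{\re^k}(u)=u^k$. By Lemma \ref{lem:disc},
$\deg_0\Delta_V=M_V(e-1)$. Clearly $\deg_0\ini_Q\Delta\le\deg_0\Delta$.

\begin{proposition}\label{prop:key}
Let $e\ge2$ be even, let $Q\in E_e$ be non-negative on $\re^k$, and let
$V'=V\cap\Zer(Q,\re^k)$. Then $\Delta_{V'}$ divides $\ini_Q\Delta_V$. Consequently,
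\[
M_{V'}(e-1)\le\deg_0\ini_Q\Delta_V\le M_V(e-1).
\]
\end{proposition}

\begin{proof}
Let $Z\in\mathcal Z(V')$ with $\mu=\mu_Z(V')>0$. Write
$\Lambda=\ini_Q\Delta_V=\Delta_Z^a\Lambda_1$, where $\Delta_Z$ does not divide
$\Lambda_1$. Different $Z$ give coprime polynomials $\Delta_Z$, so it suffices to
prove that $a\ge\mu$.

\emph{Choice of $f$.} Take a stratum $A$ of $V'$ with $Z_A=Z$ and a non-degenerate
pair $(x_0,\xi_0)$ conormal to $A$ of weight $\mu$. For large $C$, the polynomial
\[
f_0(x)=\xi_0(x)+C|x-x_0|^2+|x-x_0|^e
\]
lies in $E_e^+$ and has a Morse critical point on $V'$ at $x_0$. By the implicit
function theorem and (M1), every $f\in E_e$ near $f_0$ lies in $E_e^+$ and has a
Morse critical point $x_f\in A$ of weight $\mu$. We fix such an $f$ that is generic
in the following respects:
\begin{enumerate}
\item[(i)] it lies outside the exceptional algebraic sets of Lemma
\ref{lem:generic} (with $j=0$) for $V$ and $V'$, and of Lemma \ref{lem:disc} for
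every member of $\mathcal Z(V)\cup\mathcal Z(V')$;
\item[(ii)] $\Delta_Z(f-T)$ has no root in common with $\Lambda_1(f-T)$, or with
$\Delta_{Z'}(f-T)$ for any other $Z'\in\mathcal Z(V')$.
\end{enumerate}
Condition (ii) is generic by \eqref{eq:line}.

Put $c=f(x_f)$. Then $x_f$ is the only critical point of $f$ on $V'$ with value
$c$. Moreover, $c$ is a simple root of $\Delta_Z(f-T)$, so $\Lambda(f-T)$ vanishes
at $c$ to order exactly $a$. Choose $\eta>0$ so small that the punctured disc
$0<|T-c|\le\eta$ in $\co$ contains no root of $\Lambda(f-T)$, and no root of
$\Delta_{Z'}(f-T)$ for any $Z'\in\mathcal Z(V)\cup\mathcal Z(V')$. By (M2),
\begin{equation}\label{eq:jump}
b\bigl(V'\cap\{f\le c+\eta\},\,V'\cap\{f\le c-\eta\}\bigr)=\mu .
\end{equation}

\emph{At least $\mu$ roots.} Let $f_t=f+tQ$, which lies in $E_e^+$ for $t\ge0$. As
$t\to\infty$, the compact sets $V\cap\{f_t\le c\pm\eta\}$ decrease to
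$V'\cap\{f\le c\pm\eta\}$. By \eqref{eq:jump}, Lemma \ref{lem:shrink} and the five
lemma,
\[
b\bigl(V\cap\{f_t\le c+\eta\},\,V\cap\{f_t\le c-\eta\}\bigr)=\mu
\qquad\text{for large }t .
\]
Condition (i) for $f_t$, and the conditions $\Delta_{Z'}(f_t-(c\pm\eta))\ne0$ for
$Z'\in\mathcal Z(V)$, are Zariski open in $t$ and hold at $t=0$. So they hold for
large $t$, and (M2) applies to $f_t$ on $V$. Thus the critical points of $f_t$ on
$V$ with values in $(c-\eta,c+\eta)$ have total weight at least $\mu$.

Those of them that lie on strata with a given closure $Z'$ have weight at most
$\mu_{Z'}(V)$, and their values are distinct roots of $\Delta_{Z'}(f_t-T)$. Hence
$\Delta_V(f_t-T)$ has at least $\mu$ roots in $(c-\eta,c+\eta)$, counted with
multiplicity.

\emph{Exactly $a$ roots.} As $t\to\infty$, the polynomial
$t^{-\omega}\Delta_V(f_t-T)$ tends to $\Lambda(f-T)$ uniformly on compact subsets
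of $\co$. By Rouch\'e's theorem, for large $t$ it has exactly $a$ roots in the disc
$|T-c|<\eta$. Therefore $a\ge\mu$.
\end{proof}

\begin{corollary}\label{cor:chain}
With the notation of Theorem \ref{thm:main}, let
$B_r=\prod_{a=1}^r(2d_a-1)^{k_{a-1}-k_a}$. Then $M_{V_r}(u)\le B_ru^{k_r}$ for all
$u\ge2d_r-1$.
\end{corollary}

\begin{proof}
We use induction on $r$, starting from $V_0=\re^k$ and $M_{V_0}(u)=u^k$. Put
$u_r=2d_r-1$ and apply Proposition \ref{prop:key} with $e=2d_r$ and
$Q=\sum_{F\in\cQ_r}F^2$. Since the degrees are non-decreasing,
\[
M_{V_r}(u_r)\le M_{V_{r-1}}(u_r)\le B_{r-1}u_r^{k_{r-1}}=B_ru_r^{k_r}.
\]
The function $M_{V_r}(u)/u^{k_r}$ is non-increasing for $u>0$, because $M_{V_r}$ has
non-negative coefficients and degree at most $k_r$.
\end{proof}

\begin{proposition}\label{prop:signs}
Let $V\subset\re^k$ be a real algebraic set of dimension at most $k'$, and let
$\cP$, $d_P$ and $d_\cI$ be as in Theorem \ref{thm:main}. For each $\cI\subset\cP$,
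let $m_\cI\ge1$ be any number with $m_\cI\ge d_P-1$ for all $P\in\cI$. Then
\[
\sum_\sigma b_i(\RR(\sigma,V))\le
\sum_{\substack{\cI\subset\cP\\ j=\#\cI\le k'-i}}4^jd_\cI
\sum_{q=j}^{k'}\binom qj\delta_q(V)\,m_\cI^{q-j}.
\]
The right-hand side for $i=0$ also bounds $\sum_\sigma b(\RR(\sigma,V))$.
\end{proposition}

\begin{proof}
Fix a generic $f\in E_2^+$. Then, for each of the finitely many degree sequences
that occur below, the conclusion of Lemma \ref{lem:generic} holds for this $f$ and
generic $F_1,\dots,F_j$.

\emph{Reduction to one compact set.} For $\rho,\eps>0$ and $\theta\ge0$, let
$K=V\cap\{f\le\rho\}$, and let $C_\sigma(\theta)$ be the subset of $K$ on which
\[
|P|\le\theta\ \text{ if }\sigma(P)=0,\qquad
\sigma(P)P\ge\eps-\theta\ \text{ if }\sigma(P)\ne0 .
\]
We have $C_\sigma(0)\subset\RR(\sigma,V)$, and any given compact subset of
$\RR(\sigma,V)$ lies in $C_\sigma(0)$ once $\rho$ is large and $\eps$ is small. So we
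can fix $\rho$ and $\eps$ such that $H_*(C_\sigma(0))\to H_*(\RR(\sigma,V))$ is onto
for every $\sigma$. By Lemma \ref{lem:shrink} we can then fix $0<\theta<\eps/4$ such
that $H_*(C_\sigma(0))\to H_*(C_\sigma(2\theta))$ is an isomorphism for every
$\sigma$. It follows that
\begin{equation}\label{eq:sandwich}
C_\sigma(0)\subset S\subset C_\sigma(2\theta)
\quad\Longrightarrow\quad b_i(S)\ge b_i(C_\sigma(0))\ge b_i(\RR(\sigma,V)).
\end{equation}

Let $(c_1,c_2,c_3,c_4)=(-\eps+\theta,-\theta,\theta,\eps-\theta)$. Choose a generic
family of polynomials $F_{P,a}\in E_{d_P}$, for $P\in\cP$ and $1\le a\le4$, with
$|F_{P,a}-(P-c_a)|<\theta$ on $K$. Then $F_{P,1}>F_{P,2}>F_{P,3}>F_{P,4}$ on $K$. Put
$G_P=\prod_aF_{P,a}$. Inside $K$, the set $\{G_P\ge0\}$ is the disjoint union of
\[
\{F_{P,1}\le0\},\qquad\{F_{P,3}\le0\le F_{P,2}\},\qquad\{F_{P,4}\ge0\}.
\]
Label these three sets by $-1$, $0$ and $1$. Then
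$W=K\cap\bigcap_P\{G_P\ge0\}$ is a disjoint union of compact sets $W_\sigma$ with
$C_\sigma(0)\subset W_\sigma\subset C_\sigma(2\theta)$. By \eqref{eq:sandwich},
$\sum_\sigma b_i(\RR(\sigma,V))\le b_i(W)$.

\emph{Reduction to equations.} For a compact semi-algebraic set $S\subset K$, the
Mayer--Vietoris sequence of the cover by $\{G_P\ge0\}$ and $\{G_P\le0\}$ gives
\[
b_i(S\cap\{G_P\ge0\})\le b_i(S)+\sum_{a=1}^4b_i(S\cap\{F_{P,a}=0\}).
\]
Applying this to each $P$ in turn, we obtain
\begin{equation}\label{eq:MV}
b_i(W)\le\sum_{\cI\subset\cP}\ \sum_{\alpha\in\{1,2,3,4\}^\cI}
b_i(K\cap Y_\alpha),
\qquad Y_\alpha=\bigcap_{P\in\cI}\{F_{P,\alpha(P)}=0\}.
\end{equation}

\emph{Counting critical points.} Let $j=\#\cI$. By Lemma \ref{lem:generic}, the set
$V\cap Y_\alpha$ has dimension at most $k'-j$ and is empty if $j>k'$. So the
corresponding term of \eqref{eq:MV} vanishes unless $j\le k'-i$.

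By Lemma \ref{lem:shrink}, $K\cap Y_\alpha$ has the homology of
$V\cap Y_\alpha\cap\{f\le\rho'\}$ for some non-critical value $\rho'$ slightly larger
than $\rho$. By (M2), $b(K\cap Y_\alpha)$ is therefore at most the total weight of
the critical points of $f$ on $V\cap Y_\alpha$. Lemmas \ref{lem:generic} and
\ref{lem:count}(b) now give
\[
b(K\cap Y_\alpha)\le\sum_{Z\in\mathcal Z(V)}\mu_Z(V)\,d_\cI
\sum_{q\ge j}\binom qj\delta_q(Z)\,m_\cI^{q-j}.
\]
Substituting this in \eqref{eq:MV} proves the first assertion. For the second, sum
\eqref{eq:MV} over $i$ before substituting.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:signs} to $V=V_\ell$. Its inner sum satisfies
\begin{equation}\label{eq:inner}
\sum_{q=j}^{k'}\binom qj\delta_q(V)\,m_\cI^{q-j}
\le\binom{k'}jm_\cI^{-j}M_V(m_\cI).
\end{equation}
Since $m_\cI\ge2d_\ell-1$, Corollary \ref{cor:chain} gives
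$M_V(m_\cI)\le B_\ell\,m_\cI^{k'}$. This proves the general bound. The case
$\cP=\emptyset$ is \eqref{eq:bezout}, and \eqref{eq:simple} follows from
$d_\cI\le d^j$ and $m_\cI\le2d$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{A bound in terms of the Hilbert function}

In this subsection $e=2d$, and $\Delta=\Delta_{\co^k}$ is the classical
discriminant. Since $\Delta$ is homogeneous, $\ini_Q\Delta$ is the lowest order term
of its Taylor expansion at $Q$. So the total degree of $\ini_Q\Delta$ is the
multiplicity of $\Delta$ at $Q$, and Proposition \ref{prop:key} with $V=\re^k$
reduces our task to bounding that multiplicity.

We use the following consequence of
\cite[Chapter 10, Theorems 1.2 and 1.4]{GKZ}. Let $\mathcal A$ be the set of
exponents of the monomials of degree at most $e$. Take a coherent triangulation of
its convex hull into lattice simplices of normalized volume one, and let
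$\varphi(z)$ be the number of $k$-simplices with vertex $z$. Then the monomial
$\prod_{z\in\mathcal A}a_z^{\varphi(z)}$ in the coefficients $a_z$ occurs in the
principal $\mathcal A$-determinant, which is a multiple of $\Delta$. Hence some
monomial of $\Delta$ divides it.

\begin{lemma}\label{lem:mult}
Let $L\subset E_d^\co$ be a subspace of codimension $H$, and let
$L^2\subset E_{2d}^\co$ be the span of the products of two elements of $L$. The
multiplicity of $\Delta$ at a generic point of $L^2$ is at most $2^{k+1}(k+1)!\,H$.
\end{lemma}

\begin{proof}
We record an exponent vector by its partial sums. This unimodular change of
coordinates identifies $\mathcal A$ with the set of lattice points of the simplex
$0\le z_1\le\dots\le z_k\le2d$. The hyperplanes on which some $z_a$ or some
$z_a-z_b$ is an integer cut this simplex into simplices of normalized volume one.
This is part of the standard triangulation of $\re^k$ with $k!$ simplices in each
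unit cube, in which every lattice point is a vertex of $(k+1)!$ simplices. It is
coherent: take the sum of the absolute values of the equations of the hyperplanes
that meet the simplex. Hence $\Delta$ has a monomial in which every exponent is at
most $(k+1)!$.

Choose integer weights $w_1,\dots,w_k$ for the variables such that the monomials of
degree at most $2d$ have distinct weights $w(z)$. The \emph{initial} term of a
polynomial is its term of least weight. Let $\mathcal B$ be the set of initial
exponents of the non-zero elements of $L$. It omits exactly $H$ of the exponents of
degree at most $d$. For each $z\in\mathcal B+\mathcal B$, choose $v_z\in L^2$ whose
initial term is the monomial with exponent $z$.

Let $r$ be the multiplicity of $\Delta$ at a generic point of $L^2$. By
semicontinuity, the multiplicity is at least $r$ at every point of $L^2$. Rescaling
the variables preserves the hypersurface $\Delta=0$. So the multiplicity is at least
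$r$ at
\[
\sum_{z\in\mathcal B+\mathcal B}\gamma_z\,\tau^{-w(z)}
v_z(\tau^{w_1}X_1,\dots,\tau^{w_k}X_k)
\]
for all $\gamma_z\in\co$ and $\tau\ne0$. Letting $\tau\to0$, we see that it is at
least $r$ on the whole coordinate subspace indexed by $\mathcal B+\mathcal B$. This
means that every monomial of $\Delta$ has degree at least $r$ in the variables $a_z$
with $z\notin\mathcal B+\mathcal B$. Therefore
\[
r\le(k+1)!\cdot\#\bigl(\mathcal A\setminus(\mathcal B+\mathcal B)\bigr).
\]

Each $z\in\mathcal A$ is the sum of $\lfloor z/2\rfloor$ and $\lceil z/2\rceil$, with
rounding in each coordinate, and both are exponents of degree at most $d$. If
$z\notin\mathcal B+\mathcal B$, one of them is not in $\mathcal B$. Each rounding map
is at most $2^k$-to-one, so there are at most $2^{k+1}H$ such $z$.
\end{proof}

Suppose that $L$ has a basis of real polynomials. The sums of squares of the real
bases of $L$ are the images of the positive definite tensors under the surjection
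$\mathrm{Sym}^2L\to L^2$. They are therefore Zariski dense in $L^2$. Each of them is
non-negative and has real zero set $\Zer(L,\re^k)$.

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
Let $L\subset E_d^\co$ be the space of polynomials vanishing on $V$. It has
codimension $H_V(d)$ and a real basis, and $\Zer(L,\re^k)=V$. Choose a sum of squares
$Q$ of a real basis for which the bound of Lemma \ref{lem:mult} holds. By Proposition
\ref{prop:key},
\[
M_V(2d-1)\le\deg_0\ini_Q\Delta\le2^{k+1}(k+1)!\,H_V(d).
\]
Now use Proposition \ref{prop:signs} and \eqref{eq:inner} with $d_P=d$ and
$m_\cI=2d-1\ge d$.
\end{proof}

We recall Chardin's bound \cite{Cha}. If $X$ is irreducible of dimension $p$, the
polynomials vanishing on $X$ have codimension at most $\deg X\cdot\binom{d+p}p$ in
$E_d^\co$. The next statement contains \cite[Conjecture 2.10]{BS}, which concerns
$b_0$.

\begin{corollary}\label{cor:BS}
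Let $X\subset\co^k$ be irreducible of dimension $p$, and let $d\ge1$. Let
$Y\subset\co^k$ be the common zero set of the polynomials of degree at most $d$ that
vanish on $X$, and put $V=Y\cap\re^k$. Then for every $P\in E_d$,
\[
b(V\cap\{P\ne0\})+b(V\cap\{P=0\})\le O(k)^k\deg X\cdot d^p .
\]
If $X$ is an irreducible component of some algebraic set defined in degree at most
$d$, then it is an irreducible component of $Y$.
\end{corollary}

\begin{proof}
The real and imaginary parts of the equations of $Y$ define $V$. By Chardin's bound,
$H_V(d)\le\deg X\cdot\binom{d+p}p\le(p+1)\deg X\cdot d^p$. Apply Theorem
\ref{thm:hilbert} with $s=1$ and $k'=k$. For the last assertion, note that $Y$ lies
between $X$ and the given algebraic set.
\end{proof}

\subsection{A bound independent of the ambient dimension}

A generic projection to $\re^{2p+1}$ preserves the topology of a variety of dimension
$p$, but the polynomials of $\cP$ do not descend to the image. We therefore use
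projections only to bound $M_V$.

\begin{proposition}\label{prop:project}
Let $X\subset\co^k$ be as in Theorem \ref{thm:degree}, with $k>2p+1$, and let
$V=X\cap\re^k$. Then $M_V(2D-1)\le O(p)^pD^{p+1}$.
\end{proposition}

\begin{proof}
Put $n=2p+1$ and $e=2D$, and let $\Delta=\Delta_{\co^n}$.

\emph{Projections.} The Zariski closure $\Gamma$ of the cone
$\{\lambda(x-y)\mid x,y\in X,\ \lambda\in\co\}$ has dimension at most $n$. It contains
the directions at infinity of $X$, and all limits of tangent spaces to subvarieties of
$X$. The linear maps $\pi\colon\co^k\to\co^n$ with $\ker\pi\cap\Gamma=\{0\}$ form a
dense Zariski open set $G$.

Each $\pi\in G$ is finite and injective on $X$, and $\pi X$ is an algebraic set of
dimension at most $p$ and degree at most $D$. For irreducible $Z\subset X$, the map
$\pi$ sends $\reg Z$ into $\reg\pi Z$. It also induces a birational morphism
$\widetilde Z\to\widetilde{\pi Z}$ that is compatible with the bundles $\cO(1)$ and
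$\cT$ of Section \ref{sec:polar}. Hence $M_{\pi Z}=M_Z$. If $\pi$ is real, it maps $V$
homeomorphically onto $V_\pi=\pi X\cap\re^n$, because the unique preimage of a real
point is fixed by conjugation.

\emph{An upper bound.} Let $L_\pi$ be the space of polynomials of degree at most $D$
vanishing on $\pi X$. Its zero set is $\pi X$ by \cite[Proposition 3]{Hei}. Its
codimension is at most $D\binom{D+p}p$, by Chardin's bound applied to each component.
Shrink $G$ so that $L_\pi$ and $L_\pi^2$ have constant dimension. Then
\[
\mathcal F=\{(\pi,Q)\mid\pi\in G,\ Q\in L_\pi^2\}
\]
is a vector bundle over $G$, and so is irreducible.

For $Z\in\mathcal Z(V)$, let $a_Z(\pi,Q)$ be the exponent of $\Delta_{\pi Z}$ in
$\ini_Q\Delta$. It is the least order of vanishing of $\ini_Q\Delta$ at those
polynomials $g$ for which $g\circ\pi$ has a critical point on $\reg Z$ with value $0$.
By quantifier elimination over $\co$, this is a constructible function on
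$\mathcal F$. So it takes a constant value $a_Z$ on a dense Zariski open set, and the
same holds for $\deg_0\ini_Q\Delta$. The varieties $\pi Z$ are distinct. By Lemmas
\ref{lem:disc} and \ref{lem:mult}, for generic $(\pi,Q)$ we get
\begin{equation}\label{eq:aZ}
\begin{aligned}
\sum_{Z\in\mathcal Z(V)}a_ZM_Z(2D-1)&\le\deg_0\ini_Q\Delta\\
&\le\min\Bigl\{(2D-1)^n,\ 2^{n+1}(n+1)!\,D\tbinom{D+p}p\Bigr\}.
\end{aligned}
\end{equation}
The minimum is $O(p)^pD^{p+1}$: use the first term if $D\le p$ and the second if
$D>p$.

\emph{Comparison of the multiplicities.} It remains to show that $a_Z\ge\mu$ whenever
$\mu=\mu_Z(V)>0$. Take a stratum $A$ with $Z_A=Z$ and a non-degenerate pair
$(x_0,\xi_0)$ conormal to $A$ of weight $\mu$. By (M1) we may take $x_0\in\reg Z$.
Choose a real linear map $\pi_0$ that has first coordinate $\xi_0$ and is injective on
$T_{x_0}A$. Put
\[
f_0(y)=y_1+C|y-\pi_0x_0|^2+|y-\pi_0x_0|^e,
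\]
with $C$ large. As in Proposition \ref{prop:key}, there is a Euclidean neighbourhood
$U$ of $\pi_0$ among the real linear maps with the following property. For $\pi\in U$
and $f$ near $f_0$, the function $f\circ\pi$ has a Morse critical point
$x\in A\cap\reg Z$ of weight $\mu$.

Fix $\pi\in U\cap G$, and take a generic $f$ near $f_0$. All critical points of $f$ on
$V_\pi$ are Morse. By (M3) and the homeomorphism $V\to V_\pi$, the point $\pi x$ is
one of them and has weight $\mu$. Let $Z'$ be the Zariski closure of its stratum in
$V_\pi$. Then $f(\pi x)$ is a root of both $\Delta_{Z'}(f-T)$ and
$\Delta_{\pi Z}(f-T)$. Since $f$ is generic, $Z'=\pi Z$. Hence
$\mu_{\pi Z}(V_\pi)\ge\mu$.

Proposition \ref{prop:key}, applied in $\re^n$, now gives $a_Z(\pi,Q)\ge\mu$ whenever
$\pi\in U\cap G$ and $Q$ is the sum of squares of a real basis of $L_\pi$. These pairs
are Zariski dense in $\mathcal F$, so $a_Z\ge\mu$. Together with \eqref{eq:aZ}, this
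proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
By adding coordinates that vanish on $X$, we may assume that $k>2p+1$. Let
$V=X\cap\re^k$. Proposition \ref{prop:project} gives
$\delta_q(V)\le O(p)^pD^{p+1-q}$ for $0\le q\le p$. Apply Proposition \ref{prop:signs}
with $d_P=m_\cI=d$. Since
$\sum_j\binom sj\binom qj=\binom{s+q}q\le(s+p)^q/q!$, we obtain
\begin{align*}
\sum_\sigma b(\RR(\sigma,V))
&\le\sum_{q=0}^p\delta_q(V)(4d)^q\frac{(s+p)^q}{q!}\\
&\le O(1)^pD\sum_{q=0}^p\frac{p^q}{q!}\bigl((s+p)d\bigr)^q(pD)^{p-q}.
\end{align*}
The theorem follows because $p^q/q!\le3^p$.
\end{proof}

\end{document}
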